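\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\N{\mathbb N}
\def\E{\mathbb E}\def\P{\mathbb P}
\def\W{\mathcal W}\def\A{\mathcal A}\def\K{\mathcal K}
\def\X{\mathcal X}\def\Z{\mathcal Z}\def\D{\mathcal D}
\def\U{\mathcal U}\def\V{\mathcal V}\def\Ls{\mathfrak L}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}

\title[Mixing without a H\"ormander condition]{Exponential mixing for
analytic stochastic PDEs without a H\"ormander condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract}:
We prove a criterion for unique ergodicity and exponential mixing of
dissipative stochastic PDEs whose solutions depend analytically on the data
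and on a Gaussian noise, additive or not. Besides Lyapunov bounds and one
accessible point, it only requires that the transition probabilities charge no
analytic hypersurface. Nothing is assumed about the range of the covariance,
the Malliavin matrix or the controllability of the linearized equation. The
criterion rests on a dichotomy: either the noise controls all the unstable and
neutral Lyapunov directions, or the reachable states lie locally in an analytic
hypersurface.

We apply it to the 2D Navier--Stokes (NS) equations in a bounded domain with
no-slip walls, and to the Complex Ginzburg--Landau (CGL) equation, when the
only randomness is one Brownian motion multiplying the solution. For NS with a
bounded noise of this form, exponential mixing holds for every viscosity and
every body force on the smallest invariant subspace, which is the whole phase
space for a generic force. For such a force, an arbitrarily weak linear noise
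$\sigma u\,dW$ gives a unique stationary measure, which attracts all solutions.

\section*{Introduction}

We study the long time behavior of parabolic Stochastic Partial Differential
Equations (SPDE) whose noise depends on the solution and has far fewer
dimensions than the equation has unstable directions.

When all the unstable modes are forced, coupling methods give unique ergodicity
and exponential mixing (see \cite{EMS}, \cite{Matt}, \cite{KS}). Odasso
\cite{O} extended them to a general noise $\phi(u)dW$, provided that the range
of $\phi(u)$ contains the first $N$ modes, and Ferrario and Zanella \cite{FZ}
allowed $\phi$ to grow linearly. In these results $N$ tends to infinity as the
viscosity tends to zero. The case of a noise of small fixed dimension depending
on the unknown is raised in the introduction of \cite{O}.

For an additive noise on the torus, Hairer and Mattingly \cite{HM06},
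\cite{HM11} showed that four modes suffice at every viscosity. Dong and Peng
\cite{DP} let the amplitudes of the forced modes depend on the solution.
Kuksin, Nersesyan and Shirikyan \cite{KNS} gave a general criterion for bounded
degenerate noise. Zhao \cite{Zh} recently extended it to unbounded noise and
treated no-slip walls with $33$ localized additive forces. This theory relies
on the approximate controllability of the \emph{linearized} equation along
typical trajectories, that is, on the non-degeneracy of the Malliavin matrix.
For white noise this is usually derived from a bracket condition of H\"ormander
type (see \cite{MP}, \cite{HM11}). Controllability of the \emph{nonlinear}
equation is a more flexible property, because one may choose the control. It
yields mixing in finite dimension \cite{Sh}, and densities for
finite-dimensional projections of SPDEs \cite{AKSS}.

We show that for analytic equations a weak nonlinear property can replace the
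hypothesis on the linearized equation. It is enough that \emph{the reachable
states are not locally confined to an analytic hypersurface} (Theorem
\ref{ThCrt}). This is automatic when the Malliavin matrix is non-degenerate. It
can also be checked without computing any bracket, since an analytic relation
between reachable states survives weak limits and analytic continuation in the
control.

Our main example is the NS equation
\[
du+\nu Au\,dt+B(u)\,dt=f\,dt+\frac{\sigma u}{\sqrt{1+\eps|u|^2}}\,dW
\]
with no-slip walls, where $W$ is a real Brownian motion. The range of the
covariance is the line $\R u$, so no fixed mode is forced. For $\eps=0$ this is
the linear multiplicative noise of the theory of random attractors \cite{CF}.
We know of uniqueness results for it only when the dynamics is globally stable,
for instance when $f=0$ (see \cite{KM}). Theorem \ref{ThNS} holds for every
$\nu$ and every $f\in L^2$. It gives a unique attracting stationary measure on
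the smallest invariant subspace $H_f$, with an exponential rate if $\eps>0$. If
$\eps=0$ we assume that $\sigma$ is small enough for the mean energy to stay
bounded, and we obtain no rate. In every smooth domain, $H_f$ is the whole space
for a generic $f$, even among forces supported in a small disc. For CGL with the
noise $\sigma u\,dW$ we obtain exponential mixing for all parameters as soon as
$f$ has no symmetry (Theorem \ref{ThCGL}).

The main new step is the dichotomy of Theorem \ref{ThDich}. Its proof uses
stable manifolds, as in \cite{Ru}, and Taylor polynomials on exponentially
small balls, an idea of Yomdin \cite{Y}. Once the unstable directions are
controlled, we couple solutions by finite rank shifts of the noise, following
\cite{KNS} and the Gaussian version of Lian, Liu and Lu \cite{LLL}. In the
applications, the use of fast oscillating controls is due to Agrachev and
Sarychev \cite{AS}, and analyticity in the control was exploited in
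\cite{AKSS}, \cite{KNS}.

Section 1 collects standard tools. The criterion is stated and proved in
Section 2. Sections 3 and 4 deal with NS and CGL.

\section{Preliminaries}

\subsection{Gaussian noise and analytic maps}
Let $H$ be a separable real Hilbert space, $\W$ a separable Banach space and
$\gamma$ a centered Gaussian measure on $\W$ with full support. Products carry
the maximum norm. We fix finite-dimensional subspaces
$Z_1\subset Z_2\subset\cdots$ of the Cameron--Martin space whose union is dense
in $\W$.

\begin{Lemma}\label{lemG}
Let $Z=Z_N^n\subset\W^n$.

(i) If $\Gamma\subset\W^n$ is Borel, then for $\gamma^n$-almost every
$w\in\Gamma$ the origin is a Lebesgue density point of
$\{z\in Z: w+z\in\Gamma\}$.

(ii) If $h:\W^n\to Z$ has supremum norm and Lipschitz constant at most $\rho$,
then the image of $\gamma^n$ by $w\mapsto w+h(w)$ is within $C_Z\rho$ of
$\gamma^n$ in total variation.
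\end{Lemma}
\begin{proof}
The conditional measures of $\gamma^n$ on the cosets of $Z$ are translates of
one non-degenerate Gaussian measure on $Z$. So (i) is Lebesgue's theorem. For
small $\rho$, the map in (ii) is a bi-Lipschitz homeomorphism of each coset with
Jacobian $1+O(\rho)$, and we change variables.
\end{proof}

An \emph{analytic hypersurface} of $H$ is the zero set of a real analytic
function $\Theta$, defined on an open subset of $H$, whose differential does not
vanish.

We use the implicit function theorem in the following quantitative form, which
comes from the Cauchy estimates and the contraction principle. Let a map be
holomorphic and bounded by $M\ge2$ on the complex ball of radius $1/M$ around
one of its zeros. If its derivative in the unknown has an inverse of norm at
most $M$ at that zero, then the implicit function is holomorphic, and varies by
at most $1$, on a ball of radius $M^{-C}$, where $C$ is an absolute constant.

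\subsection{Distances between probability measures}
We write $\|\cdot\|_*$ for the norm dual to the bounded Lipschitz norm. If
$d:H^2\to[0,1]$, then $d(\mu_1,\mu_2)$ is the infimum of $\E\,d(x_1,x_2)$ over
the couplings of $\mu_1$ and $\mu_2$. The next result is the discrete time form
of the weak Harris theorem \cite[Theorem 4.8]{HMS}.

\begin{Proposition}\label{Harris}
Let $\mathcal P$ be a Markov kernel and $F\ge0$ a continuous function with
$\mathcal P^kF\le Ce^{-ck}F+C_1$ for all $k$, where $c>0$. Let $d$ be symmetric
and continuous, and vanish exactly on the diagonal. Assume that

(a) for some $\vartheta<1$, we have
$d(\mathcal P(x,\cdot),\mathcal P(x',\cdot))\le\vartheta d(x,x')$ whenever
$d(x,x')<1$;

(b) for all large $k$, the supremum of
$d(\mathcal P^k(x,\cdot),\mathcal P^k(x',\cdot))$ over
$x,x'\in\{F\le4C_1\}$ is less than $1$.

\noindent Then
$d(\mathcal P^k(x,\cdot),\mathcal P^k(x',\cdot))\le Ce^{-\kappa k}(1+F(x)+F(x'))$
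for some $\kappa>0$.
\end{Proposition}

\subsection{Lyapunov exponents}\label{SecL}
Let $(\Omega,\P,\theta)$ be ergodic, and let
$J_m(\omega)=J_1(\theta^{m-1}\omega)\cdots J_1(\omega)$ be a cocycle of compact
operators on $H$ with $\log^+\|J_1\|$ integrable. We use the multiplicative
ergodic theorem of \cite{Ru}, \cite{GQ}. Almost surely, the limit
$\lim\frac1m\log|\wedge^jJ_m\,\xi|$ exists in $[-\infty,\infty)$ for all $j$ and
all $\xi\in\wedge^jH$. For $a\ge0$, the space
\[
E_a(\omega)=\{\xi\in H:\ \lim\tfrac1m\log|J_m(\omega)\xi|<-a\}
\]
is closed and measurable, and has constant finite codimension. Since
$E_a(\omega)=J_m(\omega)^{-1}E_a(\theta^m\omega)$, the operator $J_m(\omega)$
induces an isomorphism
$\bar J_m(\omega):H/E_a(\omega)\to H/E_a(\theta^m\omega)$. There is $a'>a$ such
that, for every $\eta>0$ and all $i,m\ge0$,
\begin{equation}\label{Os}
\|J_m(\theta^i\omega)|_{E_a(\theta^i\omega)}\|\le C_\eta(\omega)e^{-a'm+\eta i},
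\qquad
\|\bar J_m(\theta^i\omega)^{-1}\|\le C_\eta(\omega)e^{am+\eta(i+m)}.
\end{equation}
For $i=0$ this is part of the cited theorem, applied to the natural extension.
The dependence on $i$ is obtained by cutting the products into long blocks and
using Birkhoff's theorem. Here $\log^+\|\bar J_1^{-1}\|$ is integrable because
$\log|\det\bar J_1|$ has an integrable positive part and a finite time average.

\section{A general criterion}

\subsection{Statement of the criterion}
Let $S:H\times\W\to H$. We consider the Markov chain
\[
u_n=S(u_{n-1},w_n)=S_n(u_0,w_1,\dots,w_n),
\]
where the $w_n$ are independent with law $\gamma$, and we denote its kernel by
$P$. For an SPDE, $S$ is the solution at time $1$ and $w_n$ is the path of the
noise on $[n-1,n]$. The first three assumptions express analyticity,
dissipativity and accessibility.

\medskip\noindent{\bf A0} {\it There is a Borel function $K\ge1$ such that, for
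each $(u,w)$, the map $S$ extends holomorphically to the complex ball of center
$(u,w)$ and radius $e^{-K(u,w)}$, and stays there within distance $1$ of
$S(u,w)$. Moreover $S$ maps bounded sets to relatively compact sets.}

\medskip\noindent{\bf A1} {\it There is a continuous $V\ge0$, bounded on bounded
sets and with bounded sublevel sets, such that $PV\le q_0V+C$ with $q_0<1$. For
every stationary measure $\mu$, we have $K\in L^1(\mu\otimes\gamma)$.}

\medskip\noindent{\bf A2} {\it There is $u_*\in H$ such that, for every bounded
set $B$ and every neighborhood $O$ of $u_*$, we have $P^n(u,O)>0$ for all
$u\in B$ and $n\ge n(B,O)$.}

\medskip The next assumption is the only non-degeneracy condition.

\medskip\noindent{\bf A3} {\it For every $u\in H$ there is $l\ge1$ such that
$S_l(u,\cdot)$ maps no nonempty open subset of $\W^l$ into an analytic
hypersurface.}

\medskip It holds if $P^l(u,\cdot)$ charges no analytic hypersurface. The last
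assumption is needed only for the rate. We set
\[
r_n(x,x',w)=|S_n(x',w)-S_n(x,w)|/|x'-x|,\qquad r_n(x,x,w)=0.
\]

\noindent{\bf A4} {\it There are $\alpha_0\in(0,1]$ and $C_0\ge2$ such that, for
all $x,x'\in H$,}
\[
\int\big(1+r_1(x,x',w)^{\alpha_0}\big)e^{V(S(x,w))}\gamma(dw)\le C_0e^{q_0V(x)}.
\]

\begin{Theorem}\label{ThCrt}
Under {\bf A0}--{\bf A3}, there is a unique stationary measure $\mu$, and
$\|P^n(u,\cdot)-\mu\|_*\to0$ uniformly on bounded sets. If {\bf A4} also holds,
there are $C,\kappa>0$ such that, for every initial law $\lambda$,
\begin{equation}\label{rate}
\|\lambda P^n-\mu\|_*\le Ce^{-\kappa n}\Big(1+\int V\,d\lambda\Big).
\end{equation}
\end{Theorem}

Let $\mu$ be an ergodic stationary measure. The shift
\[
\theta(u_0,w_1,w_2,\dots)=(u_1,w_2,w_3,\dots)
\]
is ergodic on $\Omega=H\times\W^\N$ for $\P=\mu\otimes\gamma^\N$. We set
$J_n=D_uS_n$, $\A_n=D_wS_n$ and $K_n=K(u_n,w_{n+1})$. By {\bf A0}, $J_1$ is
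compact and $\|J_1\|\le e^{K_0}$, so Section \ref{SecL} applies. We write
$E=E_0$ for the stable space.

\begin{Theorem}[The dichotomy]\label{ThDich}
Assume {\bf A0}, and let $\mu$ be an ergodic stationary measure with
$K\in L^1(\mu\otimes\gamma)$. Then at least one of the following holds.

{\rm(T)} For almost every $\omega$ there is $n$ with
$\A_n(\omega)\W^n+E(\theta^n\omega)=H$.

{\rm(H)} For almost every $\omega$ and every $l$, the map $S_l(u_0,\cdot)$ sends
a neighborhood of $(w_1,\dots,w_l)$ into an analytic hypersurface.
\end{Theorem}

Here is the plan. If (T) fails, we perturb the noise and try to return to the
stable manifold of the reference trajectory. The directions that the noise does
not reach at first order create an obstruction (Section \ref{SecObs}). Its
leading Taylor term ignores the perturbations whose effect decays very fast
(Sections \ref{SecJet} and \ref{SecKey}). It can therefore be computed in the
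remote future, where it is exponentially small. So the obstruction vanishes to
all orders, and this is an analytic relation between reachable states (Section
\ref{SecEnd}). Theorem \ref{ThCrt} is deduced from (T) in Sections
\ref{SecCoup} and \ref{SecConc}.

\subsection{Analytic stable manifolds}
We identify $H/E(\omega)$ with $Q(\omega)=E(\omega)^\perp$, and we write
$x=x^E+x^Q$. Let $\lambda_0>0$ be the number $a'$ of \eqref{Os} for $a=0$. Note
that $K_m=o(m)$ almost surely.

\begin{Lemma}\label{lemS}
For almost every $\omega$ there is a real analytic map
$\pi_\omega(u_0+x)=x^Q-\psi_\omega(x^E)$ with values in $Q(\omega)$, where
$\psi_\omega(\xi)=O(|\xi|^2)$. It is holomorphic and bounded by $1$ on a complex
ball of measurable radius $\delta(\omega)>0$. Near $u_0$,
\begin{equation}\label{equi}
\pi_{\theta^m\omega}(S_m(u,w_1,\dots,w_m))=N_m(u)\,\pi_\omega(u),
\end{equation}
where $N_m$ is an analytic matrix function with $N_m(u_0)=\bar J_m(\omega)$.
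\end{Lemma}
\begin{proof}
A sequence $u_m+x_m$ is a trajectory for the same noise if and only if
\[
x_{m+1}=J_1(\theta^m\omega)x_m+\mathcal R_m(x_m),
\]
where $|\mathcal R_m(x)|\le2e^{2K_m}|x|^2$ for $|x|<e^{-K_m}$. Let $\mathcal S$
be the space of complex sequences with norm $\sup e^{\lambda_0m/2}|x_m|$. The
map $(x_m)\mapsto(\mathcal R_m(x_m))$ is holomorphic and of second order from a
ball of $\mathcal S$ to the sequences that are $O(e^{-3\lambda_0m/4})$.

For a sequence $(f_m)$ of the latter kind, the equation
$x_{m+1}=J_1(\theta^m\omega)x_m+f_m$ with given $x_0^E$ has exactly one solution
in $\mathcal S$, and the solution operator is bounded. Indeed, by \eqref{Os},
\[
x_m^Q=-\sum_{i\ge m}\bar J_{i+1-m}(\theta^m\omega)^{-1}f_i^Q=O(e^{-2\lambda_0m/3}).
\]
Then $x_m^E$ is found by solving forward, with a source bounded by
$|f_m|+e^{K_m}|x_m^Q|$.

The implicit function theorem now gives, for each small $\xi\in E(\omega)$, a
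unique small solution in $\mathcal S$ of the nonlinear equation with
$x_0^E=\xi$. We set $\psi_\omega(\xi)=x_0^Q$. All the constants are measurable.
The shift of a sufficiently small solution is a small solution for
$\theta\omega$. So the left side of \eqref{equi} vanishes on $\{\pi_\omega=0\}$
near $u_0$, and Taylor's formula in the variable $x^Q$ gives \eqref{equi}.
\end{proof}

\subsection{The obstruction}\label{SecObs}
We identify $h\in\W^n$ with $(h,0,\dots,0)\in\W^{n+m}$. For $a\ge0$, the ranges
of the maps
\[
\W^n\to H/E_a(\omega),\qquad h\mapsto\bar J_n^{-1}[\A_nh],
\]
increase with $n$. Let $R_a(\omega)$ be their union. Clearly
$\bar J_1^{-1}R_a(\theta\omega)\subset R_a(\omega)$. By ergodicity, $\dim R_a$ is
constant, and hence
\begin{equation}\label{R}
\bar J_m(\omega)R_a(\omega)=R_a(\theta^m\omega).
\end{equation}
Write $R=R_0\subset Q$. If $R=Q$, then (T) holds. \emph{Until the end of Section
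\ref{SecEnd} we assume that $R\ne Q$.} Let $R^\perp$ be the orthogonal complement
of $R$ in $Q$. For small $h\in\W^n$ we set
\[
G_n(h)=\bar J_n^{-1}\pi_{\theta^n\omega}\big(S_n(u_0,(w_1,\dots,w_n)+h)\big)
\in R\oplus R^\perp .
\]
We say that $n$ is \emph{full} if the range of $DG_n(0)$ is $R$. Every large $n$
is full. Let $\K_n=\ker DG_n(0)=\A_n^{-1}E(\theta^n\omega)$. For a full $n$ we use
local coordinates $(x,y)\in\K_n\times R$ on $\W^n$, where $x$ is a linear
projection and $y$ is the $R$-component of $G_n$. In these coordinates
\begin{equation}\label{chart}
G_n=(y,g_n(x,y)),\qquad g_n(x,y)=O(|x|^2+|y|^2).
\end{equation}

\begin{Proposition}\label{Flat}
For almost every $\omega$ and every full $n$, we have $g_n(x,0)=0$ near $0$.
\end{Proposition}

By analyticity it suffices to prove the following for every $d\ge2$.

\medskip\noindent$(\mathrm P_d)$ {\it For almost every $\omega$ and every full
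$n$, we have $g_n(x,0)=O(|x|^d)$.}

\medskip Property $(\mathrm P_2)$ holds. We assume $(\mathrm P_d)$ and denote by
$q_\omega$ the term of degree $d$ of $g_n(\cdot,0)$. We have to show that
$q_\omega=0$.

Suppose that an analytic curve $\Gamma(s)=sh+O(s^2)$ satisfies
$G_n(\Gamma(s))=s^dc+O(s^{d+1})$. Then by \eqref{chart}, $h\in\K_n$ and
$q_\omega(h)$ is the $R^\perp$-component of $c$. Such a curve exists for every
$h\in\K_n$. So $q_\omega$ does not depend on the projection $x$, and by
\eqref{equi} it does not depend on $n$. For the same reason, if $n$ is full for
$\theta^m\omega$ and $h\in\K_n(\theta^m\omega)$, then the element $(0,h)$ of
$\W^m\times\W^n$ satisfies
\begin{equation}\label{shift}
|q_\omega(0,h)|\le\|\bar J_m(\omega)^{-1}\|\,|q_{\theta^m\omega}(h)|
\le e^{o(m)}|q_{\theta^m\omega}(h)|.
\end{equation}

\subsection{Growth of jets}\label{SecJet}
Let $\Lambda=2+\int K\,d(\mu\otimes\gamma)$. Fix $n$ and a space $Z=Z_N^n$, with a
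Euclidean norm. For $z\in Z$ we set
\[
F_m(z)=S_{n+m}(u_0,(w_1,\dots,w_{n+m})+z),\qquad M_m(z)=DF_m(z):Z\to H.
\]
By {\bf A0} and the Schwarz lemma, one step multiplies a complex perturbation of
size less than $e^{-K_i}$ by at most $e^{K_i}$. For large $m$ we have
$K_0+\dots+K_{n+m}\le(\Lambda-1)m$. Then $F_m$ is holomorphic for
$|z|<e^{-\Lambda m}$, and on that ball
\begin{equation}\label{hol}
|F_m(z)-u_{n+m}|\le Ce^{-m},\qquad\|M_m(z)\|\le e^{\Lambda m}.
\end{equation}
The same bounds hold for $f_m=S_m(\cdot,w_{n+1},\dots,w_{n+m})$ around $u_n$.
Since $M_m(0)=J_m(\theta^n\omega)\A_n|_Z$, the limits
\[
\rho_j=\lim\tfrac1m\log\|\wedge^jM_m(0)\|\in[-\infty,\infty)
\]
exist. We put $\rho_0=0$. In the next lemma it is essential that the loss
$2i\Lambda$ does not depend on $j$.

\begin{Lemma}\label{lemJ}
Almost surely, for all $n,N,i,j$,
\[
\limsup\tfrac1m\log\|D^i(\wedge^jM_m)(0)\|\le\rho_j+2i\Lambda.
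\]
\end{Lemma}
\begin{proof}
For rational $b$ and $C$, consider the set of $\omega$ such that
$\|\wedge^jM_m(0)\|\le Ce^{bm}$ for all $m$. Adding $z\in Z$ to the noise turns
$M_m(0)$ into $M_m(z)$. By Lemma \ref{lemG}(i), for almost every $\omega$ in this
set and all large $m$, we have $\|\wedge^jM_m(z)\|\le Ce^{bm}$ on at least half of
the real ball $B_m=\{|z|\le e^{-2\Lambda m}\}$.

By \eqref{hol}, $\wedge^jM_m$ differs on $B_m$ from its Taylor polynomial of
degree $p$ by $O(e^{(j-p-1)\Lambda m})$. We fix $p\ge i$ so that this is
$O(e^{bm})$. A polynomial of degree $p$ which is bounded by $1$ on half of the
unit ball of $Z$ has coefficients bounded by a constant depending only on $p$ and
$Z$. This is Remez's inequality, and it extends to vector values by duality.
After rescaling we get $\|D^i(\wedge^jM_m)(0)\|=O(e^{bm+2i\Lambda m})$. Finally,
every rational $b>\rho_j$ is admissible with some $C$.
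\end{proof}

\subsection{Fast decaying perturbations}\label{SecKey}

\begin{Lemma}\label{lemK}
There is $a=a(d,\Lambda)>0$ such that, almost surely and for every full $n$,
\[
q_\omega(h+h')=q_\omega(h)\qquad\text{if }h\in\K_n
\text{ and }\A_nh'\in E_a(\theta^n\omega).
\]
\end{Lemma}
\begin{proof}
It suffices to show that $\ell(Dq_\omega(h)h')=0$ for all such $h,h'$ and every
linear form $\ell$ on $R^\perp$. A dense subspace meets a closed subspace of
finite codimension densely. So we may assume that $h$ and $h'\ne0$ belong to
$Z=Z_N^n$, and that $DG_n(0)Z=R$. We restrict all maps to $Z$, including the chart
\eqref{chart}. Let $\Gamma(s)$ be the curve with coordinates $(sh,0)$, so that
$G_n(\Gamma(s))=O(s^d)$.

\emph{Step 1: an almost conormal covector.} Define a linear form on $Q$ by
\[
\ell_s(y,y^\perp)=\ell\big(y^\perp-D_yg_n(sh,0)y\big).
\]
In the chart, $\ell_sDG_n(\Gamma(s))$ is the form
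$(x,y)\mapsto\ell(D_xg_n(sh,0)x)$. Hence
\begin{equation}\label{c}
\ell_sDG_n(\Gamma(s))=s^{d-1}c+O(s^d),\qquad c\in Z^*,\quad
c(h')=\ell(Dq_\omega(h)h').
\end{equation}

\emph{Step 2: transport to time $n+m$.} By recurrence, there is $\delta_0>0$ such
that $\delta(\theta^{n+m}\omega)\ge\delta_0$ for infinitely many $m$. We keep only
these $m$. Write $\pi_m=\pi_{\theta^{n+m}\omega}$ and $u(s)=F_0(\Gamma(s))$. By
\eqref{equi} we have $\pi_m\circ f_m=N_m\pi_0$. Since $\pi_0(u(s))=O(s^d)$,
\begin{equation}\label{Nm}
D(\pi_m\circ f_m)(u(s))=N_m(u(s))\,D\pi_0(u(s))+O(s^d).
\end{equation}
Consider the linear form on $H$ given by
\[
\varphi_m(s)=\ell_s\,\bar J_n^{-1}N_m(u(s))^{-1}D\pi_m(F_m(\Gamma(s))).
\]
By \eqref{c} and \eqref{Nm},
\begin{equation}\label{phi}
\varphi_m(s)\,M_m(\Gamma(s))=s^{d-1}c+O(s^d).
\end{equation}

We now bound the Taylor coefficients in $s$ of order less than $d$. By
\eqref{hol} and the Cauchy estimates, those of $D\pi_m(F_m(\Gamma(s)))$ and of
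$D(\pi_m\circ f_m)(u(s))$ are $O(e^{d\Lambda m})$. The map $D\pi_0$ is the
identity on $Q(\theta^n\omega)$, so \eqref{Nm} gives the same bound for
$N_m(u(s))$. Also $\|N_m(u(0))^{-1}\|\le e^{o(m)}$ by \eqref{Os}. Therefore the
coefficients of $\varphi_m$ of order less than $d$ are $O(e^{bm})$, where $b$
depends only on $d$ and $\Lambda$. We set $a=b+2d\Lambda+1$.

\emph{Step 3: contraction with a volume.} Let $j-1$ be the codimension in $Z$ of
$Z\cap\A_n^{-1}E_a(\theta^n\omega)$. Let $\sigma_1\ge\sigma_2\ge\cdots$ be the
singular values of $M_m(0)$. Let $(z_i)$ be an orthonormal basis of $Z$ whose
images by $M_m(0)$ are orthogonal and have norms $\sigma_i$. Both depend on $m$.
By \eqref{Os} and the min-max principle,
\begin{equation}\label{sv}
\sigma_j+|M_m(0)h'|=O(e^{-a'm}),\qquad\sigma_i\ge e^{-am-o(m)}\quad\text{for }i<j.
\end{equation}
In particular $\rho_{j-1}$ is finite and $\rho_j\le\rho_{j-1}-a$.

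Let $i\ge j$. Take the interior product of $\varphi_m(s)$ with
\[
\wedge^jM_m(\Gamma(s))\,(z_1\wedge\dots\wedge z_{j-1}\wedge z_i),
\]
and consider its coefficient of order $d-1$. By \eqref{phi} this coefficient is a
sum of $j$ orthogonal terms, one of which is
$\pm c(z_i)M_m(0)z_1\wedge\dots\wedge M_m(0)z_{j-1}$. On the other hand, Step 2
and Lemma \ref{lemJ} bound its norm. We obtain
\[
|c(z_i)|\,\sigma_1\cdots\sigma_{j-1}\le e^{(b+\rho_{j-1}-a+2d\Lambda)m+o(m)}.
\]
Since $\sigma_1\cdots\sigma_{j-1}=e^{\rho_{j-1}m+o(m)}$, it follows that
$|c(z_i)|\le e^{-m+o(m)}$.

For $i<j$, \eqref{sv} gives $|(h',z_i)|\le|M_m(0)h'|/\sigma_i\to0$. Thus every
term of $c(h')=\sum_i(h',z_i)c(z_i)$ tends to zero, and $c(h')=0$.
\end{proof}

\subsection{Proof of the dichotomy}\label{SecEnd}

\begin{proof}[Proof of Proposition \ref{Flat}]
Take $a$ from Lemma \ref{lemK}. There are $n_0$, $C$ and a set $\Omega_0$ of
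positive probability on which the following holds. The map
$\W^{n_0}\to R_a(\omega)$ of Section \ref{SecObs} has a right inverse of norm at
most $C$, and the quantities $K_0,\dots,K_{n_0}$, $1/\delta(\theta^{n_0}\omega)$
and $\|\bar J_{n_0}^{-1}\|$ are at most $C$. On $\Omega_0$ the integer $n_0$ is
full, and the implicit function theorem gives a uniform bound
$|q_\omega(h)|\le C'\|h\|^d$ on $\K_{n_0}$.

Now let $\omega$ be typical and $h\in\K_n$. Then $|\A_mh|=O(e^{-\lambda_0m})$, and
by \eqref{R} the class of $\A_mh$ belongs to $R_a(\theta^m\omega)$. For the
infinitely many $m\ge n$ with $\theta^m\omega\in\Omega_0$, we can therefore find
$h_m\in\W^{n_0}$ such that
\[
\|h_m\|=O(e^{-\lambda_0m}),\qquad
\A_{m+n_0}\big(h-(0,h_m)\big)\in E_a(\theta^{m+n_0}\omega).
\]
In particular $h_m\in\K_{n_0}(\theta^m\omega)$. By Lemma \ref{lemK} and
\eqref{shift},
\[
|q_\omega(h)|=|q_\omega(0,h_m)|\le e^{-d\lambda_0m+o(m)}.
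\]
Hence $q_\omega=0$, and $(\mathrm P_{d+1})$ holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThDich}]
Fix $l$, and let $n$ be full for $\theta^l\omega$. By \eqref{R}, $l+n$ is full for
$\omega$. For $u$ near $u_l$ and small $z\in\W^n$, set
\[
G(u,z)=\bar J_{l+n}^{-1}\pi_{\theta^{l+n}\omega}
\big(S_n(u,(w_{l+1},\dots,w_{l+n})+z)\big).
\]
At $(u_l,0)$, the range of $D_zG$ is $R$ and that of $D_uG$ is $Q$. So there is an
analytic map $z(u)$, with $z(u_l)=0$, such that $G(u,z(u))\in R^\perp$. Let
$\ell\ne0$ be a linear form on $Q$ which vanishes on $R$, and set
$\Theta(u)=\ell(G(u,z(u)))$. Then $d\Theta(u_l)=\ell D_uG\ne0$.

Let $u=S_l(u_0,(w_1,\dots,w_l)+h)$ with $h$ small. Then
$G(u,z(u))=G_{l+n}(h,z(u))$. The $R$-component of this vector is zero, so the
vector itself is zero by Proposition \ref{Flat}. Thus $\Theta(u)=0$, which proves
(H).
\end{proof}

\subsection{Construction of a coupling}\label{SecCoup}
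From now on we assume {\bf A0}--{\bf A3}. Let $X_0$ be the closure of the set of
all points $S_k(u_*,w)$. It is invariant. By {\bf A0}, {\bf A1} and the
Krylov--Bogolyubov argument, it carries an ergodic stationary measure $\mu$.
Assumption {\bf A3} excludes (H), so $\mu$ satisfies (T). We set $c=\lambda_0/2$.

\begin{Lemma}\label{lemC}
Let $\eta\in(0,1)$. For every large $n$ there are an open set $\U$ with
$\mu(\U)>1-\eta$, sets $\mathcal C_x\subset\W^n$ with
$\gamma^n(\mathcal C_x)>1-\eta$ for $x\in\U$, numbers $\delta,L>0$, and maps
$T_{x,x'}:\W^n\to\W^n$ defined for $|x-x'|\le\delta$, all depending measurably on
the parameters, such that

(a) the image of $\gamma^n$ by $T_{x,x'}$ is within $L|x-x'|$ of $\gamma^n$ in
total variation;

(b) $|S_n(x',T_{x,x'}w)-S_n(x,w)|\le\varrho|x-x'|$, where $\varrho=e^{-cn}$ if
$x\in\U$ and $w\in\mathcal C_x$, and $\varrho=1+r_n(x,x',w)$ otherwise.
\end{Lemma}
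\begin{proof}
Let $\mathcal G_n$ be the open set of $(u,w)\in H\times\W^n$ such that
$\|J_n-\A_n\mathsf K\|<e^{-cn}$ for some $N$ and some bounded operator
$\mathsf K:H\to Z_N^n$. By (T), for almost every $\omega$ there are $n_1$ and
$\mathsf K:H\to Z_N^{n_1}$ such that $J_{n_1}-\A_{n_1}\mathsf K$ has its range in
$E(\theta^{n_1}\omega)$. Then $\|J_n-\A_n\mathsf K\|=O(e^{-\lambda_0n})$. Hence
$(\mu\otimes\gamma^n)(\mathcal G_n)\to1$.

For large $n$, the following therefore holds for all $u$ in a set of
$\mu$-measure greater than $1-\eta$: there is a compact set $\mathcal C$ with
$\{u\}\times\mathcal C\subset\mathcal G_n$ and $\gamma^n(\mathcal C)>1-\eta$. Fix
such a $u$. Cover $\mathcal C$ by finitely many small balls $O_i$, and take a
small ball $U$ around $u$. We can arrange that
$\sup_{U\times O_i}\|J_n-\A_n\mathsf K_i\|<e^{-cn}$ for suitable $\mathsf K_i$, and
that $D^2S_n$ is bounded on the doubled balls. Take Lipschitz functions
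$\chi_i\ge0$ supported in $O_i$, whose sum is at most $1$ and equals $1$ on
$\mathcal C$. For $x\in U$ and $\xi=x'-x$, set
\[
T_{x,x'}w=w-\sum_i\chi_i(w)\mathsf K_i\xi .
\]
Lemma \ref{lemG}(ii) gives (a). Uniformly in $x$ and $w$, the difference in (b)
equals
\[
\sum_i\chi_i(J_n-\A_n\mathsf K_i)\xi
+\Big(1-\sum_i\chi_i\Big)\big(S_n(x',w)-S_n(x,w)\big)+O(|\xi|^2),
\]
which gives (b) for small $\delta$. Finally, let $\U$ be the union of finitely many
such balls $U$, with $\mu(\U)>1-\eta$. For $x\in\U$ we use the first ball that
contains $x$. For $x\notin\U$ we take the identity.
\end{proof}

We iterate this construction with independent $w^j$ of law $\gamma^n$:
\[
x_{j+1}=S_n(x_j,w^j),\qquad x'_{j+1}=S_n(x'_j,T_{x_j,x'_j}w^j),\qquad
d_j=|x_j-x_j'|.
\]
At each step we couple $T_{x_j,x_j'}w^j$ maximally with a variable of law
$\gamma^n$, and we declare a \emph{failure} if the two differ. If $d_j>\delta$, we
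also declare a failure, and we replace $x_j'$ by $x_j$ before making the step. Up
to the first failure, $(x'_j)$ agrees with a true trajectory of $P^n$. With
$L'=\max(L,1/\delta)$,
\begin{equation}\label{fail}
d_{j+1}\le\varrho_jd_j,\qquad
\P(\text{failure at step }j\mid\text{past})\le\min(1,L'd_j).
\end{equation}

\subsection{Conclusion}\label{SecConc}
We first note that the positivity in {\bf A2} is uniform: for all large $k$,
\begin{equation}\label{acc}
\inf_{u\in B}P^k(u,O)>0.
\end{equation}
Indeed, by {\bf A0} the first step leads to a fixed compact set with probability at
least $1/2$, and $P^{k-1}(\cdot,O)$ is lower semicontinuous and positive on that
set.

\medskip\emph{Convergence.} Let $K^{(n)}=K_0+\dots+K_{n-1}$. Set $g(x,w)=e^{-cn}$ if
$x\in\U$ and $w\in\mathcal C_x$, and $g=2e^{K^{(n)}}$ otherwise. Then
$\varrho\le g$ whenever $|x-x'|<e^{-K^{(n)}}$. The variables $K^{(n)}/n$ are
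uniformly integrable, so we can choose $\eta$ and $n$ with
$\int\log g\,d(\mu\otimes\gamma^n)<0$.

By Birkhoff's theorem for a suitable ergodic component of $\mu$ under $P^n$, there
are $\bar x\in X_0$ and $c'>0$ with the following property. If $x_0=\bar x$, then
for an almost surely finite $M$ and all $j$,
\[
\prod_{i<j}g(x_i,w^i)\le Me^{-2c'j},\qquad e^{K^{(n)}(x_j,w^j)}\le Me^{c'j}.
\]
Let $M_0^2d_0<1$. On $\{M\le M_0\}$, induction gives $d_j\le M_0d_0e^{-2c'j}$ for all
$j$. By \eqref{fail}, the probability of a failure is at most
$\P(M>M_0)+CM_0d_0$. Letting $d_0\to0$ and then $M_0\to\infty$, we get
\begin{equation}\label{e}
\lim_{x'\to\bar x}\ \sup_j\|P^{nj}(x',\cdot)-P^{nj}(\bar x,\cdot)\|_*=0.
\end{equation}

Since $\bar x\in X_0$, \eqref{acc} also holds for the neighborhoods $O$ of $\bar x$.
Together with {\bf A1}, this shows that two independent trajectories of $P^n$ visit
$O$ simultaneously at a finite time, and that this time is tight when the initial
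points range over a bounded set. By the strong Markov property and \eqref{e},
$\|P^{nj}(x,\cdot)-P^{nj}(x',\cdot)\|_*\to0$ uniformly on bounded sets. We integrate
in $x'$ against $\mu$, and in $x$ against $P^i(u,\cdot)$ for $0\le i<n$. This gives
the convergence in Theorem \ref{ThCrt}, and hence uniqueness.

\medskip\emph{Exponential rate.} Assume {\bf A4}. We apply Lemma \ref{lemC} again,
with $\eta\le1/2$ and $\eta\log C_0\le\alpha_0c/16$. Set
\[
X_j=\alpha_0\log\varrho_j+V(x_{j+1})-V(x_j),\qquad\Sigma_m=X_0+\dots+X_{m-1}.
\]
Iterating {\bf A4}, we get, for any initial pair,
\begin{equation}\label{expX}
\E\,e^{X_0}\le C_0^ne^{-(1-q_0)V(x_0)}.
\end{equation}
So $\E X_0\le n\log C_0$ always, and $\E X_0\le-\alpha_0cn/4$ if $V(x_0)$ exceeds some
$V_0$.

If $n$ is large, the second bound also holds for $x_0\in\U$. Indeed, when
$q_0^n\le1/2$, {\bf A1} shows that the event $w^0\in\mathcal C_{x_0}$ contributes at
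most $C-\alpha_0cn/2$ to $\E X_0$. By Jensen's inequality and \eqref{expX}, its
complement contributes at most $\eta n\log C_0+1$.

By the convergence already proved, $P^{nj}(x,\U)>1-\eta$ for all large $j$,
uniformly on $\{V\le V_0\}$. For these $j$ and $x_0$ we have
$\E X_j\le-\alpha_0cn/16$. For a general $x_0$, we split the sum $\Sigma_m$ at the
entrance time of $(x_j)$ in $\{V\le V_0\}$, and we find
$\E\Sigma_m\le C-\alpha_0cnm/16$. We fix $m$ so that $\E\Sigma_m\le-1$ for all
initial pairs.

By \eqref{expX}, $\E e^{\Sigma_m}\le1/2$ if $V(x_0)$ is large. Otherwise $\Sigma_m$ is
uniformly bounded below and $\E e^{\Sigma_m}\le C_0^{nm}$, so that
$\E e^{\alpha\Sigma_m}\le1-\alpha+C\alpha^2$ for $\alpha\le1/2$. Hence there are
$\alpha,\vartheta\in(0,1)$ with $\E e^{\alpha\Sigma_m}\le\vartheta$ in all cases. Let
$\beta=\alpha\alpha_0$ and, for $N\ge1$,
\[
d(x,x')=\min\big(1,\ N|x-x'|^\beta e^{\alpha\min(V(x),V(x'))}\big).
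\]
Suppose that $d(x_0,x_0')<1$ and $V(x_0)\le V(x'_0)$. By \eqref{fail},
\[
d_j^\beta e^{\alpha V(x_j)}\le d_0^\beta e^{\alpha V(x_0)}e^{\alpha\Sigma_j}.
\]
So $\E\,d(x_m,x'_m)\le\vartheta d(x_0,x_0')$. The probability of a failure during the
first $m$ steps is at most $\sum_{j<m}\E(L'd_j)^\beta\le CN^{-1}d(x_0,x_0')$. For
large $N$, condition (a) of Proposition \ref{Harris} thus holds for
$\mathcal P=P^{nm}$. We take $F=e^V$. Condition (b) follows from \eqref{acc}, with
independent trajectories.

We conclude that $\|P^k(x,\cdot)-\mu\|_*\le Ce^{V(x)-2\kappa k}$ for some $\kappa>0$.
Moreover $P^ke^V\le Ce^{q_0^kV}$ by {\bf A4} and Jensen's inequality. Therefore
\[
\|P^{2k}(x,\cdot)-\mu\|_*\le\min\big(2,Ce^{q_0^kV(x)-2\kappa k}\big)
\le Ce^{-2\kappa k}+2q_0^kV(x),
\]
and likewise at odd times. This gives \eqref{rate} and ends the proof of Theorem
\ref{ThCrt}. \qed

\section{The two-dimensional Navier--Stokes equations}

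\subsection{Notations and main result}
Let $D\subset\R^2$ be a smooth bounded connected domain. Let $H$ and $H^1$ be the
closures of the divergence free test fields for the norms $|u|=\|u\|_{L^2}$ and
$\|u\|=\|\nabla u\|_{L^2}$, and let $H^{-1}$ be the dual of $H^1$. Let $A$ be the
Stokes operator, $\lambda_1$ its first eigenvalue, and $\Pi_\lambda$ the projection on
the eigenspace of an eigenvalue $\lambda$. Let $B(u)$ be the Leray projection of
$(u\cdot\nabla)u$. For $\nu>0$, $f\in H$, $\sigma\ne0$ and $\eps\ge0$, we consider the
It\^o equation
\begin{equation}\label{NS}
du+\nu Au\,dt+B(u)\,dt=f\,dt+\chi(|u|^2)u\,dW,\qquad
\chi(p)=\frac\sigma{\sqrt{1+\eps p}},
\end{equation}
where $W$ is a real Brownian motion. The noise coefficient is globally Lipschitz, so
\eqref{NS} defines a Markov semigroup $(P_t)$ on $H$.

Let $H_f$ be the smallest closed subspace of $H$ which contains $f$, is stable under
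every $\Pi_\lambda$, and contains $B(a)$ whenever it contains a finite sum $a$ of
eigenfunctions. It does not depend on $\nu$, $\sigma$, $\eps$, and it is invariant
under \eqref{NS}.

\begin{Theorem}\label{ThNS}
Let $\nu>0$, $f\in H$ and $\sigma\ne0$ be arbitrary.

(i) If $\eps>0$, then \eqref{NS} has a unique stationary measure $\mu$ on $H_f$. There
are $C,\kappa>0$ such that, for every law $\lambda$ on $H_f$,
\[
\|\lambda P_t-\mu\|_*\le Ce^{-\kappa t}\Big(1+\int|u|^2\lambda(du)\Big).
\]

(ii) If $\eps=0$ and $\sigma^2<2\nu\lambda_1$, then \eqref{NS} has a unique stationary
measure $\mu$ on $H_f$, and $\lambda P_t\to\mu$ weakly for every law $\lambda$ on $H_f$.

(iii) We have $H_f=H$ for all $f$ outside the zero sets of countably many nonzero
polynomials, each involving finitely many Fourier coefficients of $f$. The same holds
within the space $H(O)$, the closure of $\nabla^\perp C_c^\infty(O)$, for any nonempty
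open set $O\subset D$.
\end{Theorem}

In (iii), the exceptional set is meager, and negligible for every Gaussian measure
with full support. We prove (i) and (ii) by applying Theorem \ref{ThCrt} on $H_f$.
Here $\W$ is the space of continuous functions on $[0,1]$ that vanish at $0$, and
$\gamma$ is the Wiener measure.

\subsection{Energy estimates and Lyapunov structure}\label{SecE}
If $\eps=0$ and $\sigma^2<2\nu\lambda_1$, It\^o's formula gives
$\E|u(t)|^2\le e^{-ct}|u_0|^2+C$ for some $c>0$. We take $V=|u|^2$. Every stationary
measure has a second moment.

Now let $\eps>0$, so that the noise coefficient is bounded. With $b=\nu\lambda_1/2$ and
$e(t)=e^{b(t-1)}$, we have on $[0,1]$
\[
d(e|u|^2)\le e\,(C-\nu\|u\|^2)dt+dM,\qquad d\langle M\rangle\le Ce\|u\|^2dt.
\]
The exponential martingale inequality gives, for a small $\kappa_0>0$,
\begin{equation}\label{en}
\E\exp\Big(2\kappa_0|u(1)|^2+\kappa_0\nu e^{-b}\int_0^1\|u\|^2dt\Big)
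\le C\exp\big(2\kappa_0e^{-b}|u_0|^2\big).
\end{equation}
The difference $r$ between $u$ and another solution satisfies
$d|r|^2\le C(1+\|u\|^2)|r|^2dt+dM'$, where $M'$ is a local martingale. As in \cite{O},
this yields
\begin{equation}\label{diff}
\E\Big(|r(1)|^2\exp\Big(-C\int_0^1\|u\|^2dt\Big)\Big)\le C|r(0)|^2.
\end{equation}
By H\"older's inequality, \eqref{en} and \eqref{diff} give {\bf A4} with
$V=\kappa_0|u|^2$, $q_0=e^{-b}$ and a small $\alpha_0$. It follows that
$PV\le q_0V+C$, and that every stationary measure integrates $e^V$.

\subsection{Analytic dependence on the noise}\label{SecP}
We use the transformation of Doss \cite{Do} and Sussmann \cite{Su}. If $W$ is replaced
by an absolutely continuous path $w$ in the Stratonovich form of \eqref{NS}, one gets
\begin{equation}\label{det}
u'+\nu Au+B(u)=f+y'u,\qquad y'=\chi(|u|^2)w'-\iota(|u|^2),\qquad y(0)=0,
\end{equation}
where $\iota(p)=\frac12\sigma^2(1+\eps p)^{-2}$. Let $Y(s,p)$ solve
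$\partial_sY=\chi(e^{2Y}p)$ with $Y(0,p)=0$. The flow of the noise coefficient is
$U\mapsto e^{Y(s,|U|^2)}U$. We have $|Y|\le|\sigma s|$ and
\[
\varkappa:=(1+2p\,\partial_pY)^{-1}=\chi(p)/\chi(e^{2Y}p)\in[e^{-|Y|},e^{|Y|}].
\]
Set $u=e^YU$, where $p=|U|^2$ and $Y=Y(w(t),p)$. Then \eqref{det} becomes
\begin{equation}\label{DS}
\begin{gathered}
U'+\nu AU+e^YB(U)=e^{-Y}f+x'U,\qquad U(0)=u_0,\\
x'=\varkappa\,\big[2\partial_pY\,\big(\nu\|U\|^2-e^{-Y}(f,U)\big)-\iota(e^{2Y}p)\big],
\qquad x(0)=0,
\end{gathered}
\end{equation}
with $y=x+Y$. This system makes sense for every $w\in\W$. We define $S(u_0,w)=u(1)$.
By It\^o's formula, $u$ solves \eqref{NS} when $w$ is a Brownian motion. Note that
$v=e^{-y}u=e^{-x}U$ solves
\begin{equation}\label{v}
v'+\nu Av+e^yB(v)=e^{-y}f,\qquad v(0)=u_0 .
\end{equation}
We write $\X=C([0,1];H)\cap L^2(0,1;H^1)$.

\begin{Lemma}\label{lemA}
The map $S$ is well defined on $H_f\times\W$ and satisfies {\bf A0}, {\bf A1} and
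{\bf A2}. For fixed $u_0$, the map $w\mapsto y$ is a homeomorphism of $\W$.
\end{Lemma}
\begin{proof}
The nonlinear terms of \eqref{DS} map $\X$ to $L^2(0,1;H^{-1})+L^1(0,1;H)$. The usual
contraction argument gives a unique local solution, with values in $H_f$. It satisfies
\[
\tfrac12p'=\varkappa\,\big(-\nu\|U\|^2+e^{-Y}(f,U)-\iota p\big).
\]
So it is global, and $\|U\|_\X^2\le Ce^{C\|w\|}(1+|u_0|^2)$.

Let $M$ denote any quantity of the form $Ce^{C\|w\|}(1+|u_0|)^C$. We have
$\mathrm{Re}(1+\eps e^{2Y}p)\ge1/2$ if $|\mathrm{Im}\,Y|\le\pi/8$,
$|\mathrm{Re}\,Y|\le|\sigma|\|w\|+1$ and $p$ is within $1/M$ of $[0,\infty)$. By
Gronwall's lemma, $Y$ and the other coefficients of \eqref{DS} are therefore
holomorphic and bounded by $M$ within distance $1/M$ of
$[-\|w\|,\|w\|]\times[0,\infty)$. So the mild form of \eqref{DS} is holomorphic and
bounded by $M$ on the ball of radius $1/M$ around $(U,u_0,w)$.

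Consider the equation linearized in $U$, with unknown $\xi$ and source $h$. The
variation of $Y$ is at most $M|\xi|$, and that of $x'$ is at most
$M(1+\|U\|^2)|\xi|+M\|U\|\|\xi\|$. Ladyzhenskaya's inequality then gives
\[
(|\xi|^2)'+\nu\|\xi\|^2\le M(1+\|U\|^2)|\xi|^2+2(h,\xi).
\]
Hence the linearized operator has an inverse of norm at most $e^M$. The implicit
function theorem gives the first part of {\bf A0} with $K=M$. If $\eps=0$, then
$Y=\sigma w$ and $x'=-\sigma^2/2$. The factor $M$ in the last display can then be
replaced by $Ce^{C\|w\|}$, and we get $K=Ce^{C\|w\|}(1+|u_0|^2)$. In both cases
{\bf A1} follows from Section \ref{SecE}.

For $(u_0,w)$ in a bounded set, $y$ is bounded. The standard smoothing estimate for
\eqref{v} then bounds $v(1)$ in $H^1$, which completes {\bf A0}. For
$w(t)=-\tau t/\sigma$ with $\tau>0$, \eqref{det} gives
$|u|'\le|f|-\tau|u|(1+\eps|u|^2)^{-1/2}$. For large $\tau$, this control sends a given
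ball into a given neighborhood of $0$. So {\bf A2} holds with $u_*=0$.

Finally, given $y\in\W$, solve \eqref{v} and put $m=|v|^2$. With
$\Psi(y,m)=\int_0^y\chi(e^{2s}m)^{-1}ds$, define
\[
w(t)=\Psi(y(t),m(t))-\int_0^t\partial_m\Psi(y,m)\,m'\,ds
+\int_0^t\frac\iota\chi(e^{2y}m)\,ds .
\]
This map $y\mapsto w$ is continuous on $\W$, because $m'=-2\nu\|v\|^2+2e^{-y}(f,v)$
depends continuously on $y$ in $L^1$. By \eqref{det}, it is the two-sided inverse of
$w\mapsto y$ on absolutely continuous paths. By density, the same is true on $\W$.
\end{proof}

\subsection{Absence of analytic relations}\label{SecA3}
We now verify {\bf A3} with $l=1$. In \eqref{v}, the coefficients of $B$ and $f$ are tied
to each other. Weak limits will untie them, and analytic continuation will then allow
us to switch the nonlinearity off, which no actual control can do.

Suppose that $\Theta$ is analytic near $S(u_0,w_0)$ in $H_f$, and that
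$\Theta(S(u_0,w))=0$ for all $w$ near $w_0$. We show that $\Theta$ vanishes near
$S(u_0,w_0)$. Let $y_0$ and $v_0$ correspond to $w_0$, and let $\alpha_*=e^{y_0}$ and
$\beta_*=e^{-y_0}$. We extend $\Theta$ to $H$ by orthogonal projection, and we set
$\Theta_1(v)=\Theta(e^{y_0(1)}v)$.

Let $\Z=L^4(0,1;H\cap L^4(D))$, which contains $\X$. For $\alpha\in L^\infty(0,1)$ and
$z\in\Z$, the equation
\begin{equation}\label{aux}
\tilde v'+\nu A\tilde v+\alpha B(\tilde v+z)=\beta_*f,\qquad\tilde v(0)=u_0,
\end{equation}
has a unique solution in $\X$. The map $\V(\alpha,z)=\tilde v(1)$ is analytic, by the
implicit function theorem. Let $z_g$ solve $z'+\nu Az=g$ with $z(0)=0$, and write
$[g]=(z_g,z_g(1))\in\Z\times H$. Adding $g$ to the right side of \eqref{aux} turns the
endpoint into $z_g(1)+\V(\alpha,z+z_g)$. Below, $\rightharpoonup$ denotes weak-$*$
convergence in $L^\infty(0,1)$.

\begin{Lemma}\label{lemW}
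(a) If $\zeta_k\rightharpoonup0$ and $h\in L^2(0,1;H^{-1})$, then $z_{\zeta_kh}\to0$ in
$\X$.

(b) If $\alpha_k\rightharpoonup\alpha$ and $z_k\to z$ in $\Z$, then
$\V(\alpha_k,z_k)\to\V(\alpha,z)$.

(c) If $a\in H^1$, $\zeta_k\rightharpoonup\kappa_1$ and
$\zeta_k^2\rightharpoonup\kappa_2$, then $\V(\alpha,z+\zeta_ka)$ tends to the endpoint
$\V_\kappa(\alpha,z)$ of \eqref{aux} with $B(\tilde v+z)$ replaced by
\[
B(\tilde v+z)+\kappa_1DB(\tilde v+z)a+\kappa_2B(a).
\]
This endpoint is analytic in $(\alpha,z,\kappa)$.
\end{Lemma}
\begin{proof}
The maps $h\mapsto z_{\zeta_kh}$ are uniformly bounded, and (a) is clear when $h$ has
finitely many modes. This proves (a). For (b) and (c), insert the solution of the limit
equation in the $k$-th equation. The defect is a finite sum of terms as in (a), plus a
term that tends to $0$ in $L^2(0,1;H^{-1})$. We subtract the Stokes solutions of the
former terms, which tend to $0$ in $\X$. The new defect tends to $0$ in
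$L^2(0,1;H^{-1})$, and the energy estimate for the difference concludes. Analyticity
follows from the implicit function theorem.
\end{proof}

Let $\D_2$ be the open ball of radius $\eta$ around $0$ in $\Z\times H$, and let
\[
\D_1=\{\alpha\in L^\infty:\ \|\alpha\|_\infty<\|\alpha_*\|_\infty+1,\
\|\alpha-\alpha_*\|_{L^1}<\eta\}.
\]
By Lemma \ref{lemW}(b), for small $\eta$ the function
\[
\Xi(\alpha,z,c)=\Theta_1\big(c+\V(\alpha,z)\big)
\]
is defined and analytic on the convex open set $\D_1\times\D_2$. We say that a linear
subspace $\Ls$ of $\Z\times H$ is \emph{null} if $\Xi$ vanishes on
$\D_1\times(\D_2\cap\Ls)$.

\medskip\emph{Step 1: the space $\{[\zeta f]:\zeta\in L^\infty\}$ is null.} By Lemma
\ref{lemA},
\begin{equation}\label{z1}
\Xi\big(\alpha,[(\beta-\beta_*)f]\big)=0
\end{equation}
for $(\alpha,\beta)=(\alpha_*e^h,\beta_*e^{-h})$, whenever $h$ is continuous,
$h(0)=h(1)=0$ and $|h|\le\eta_1$, with $\eta_1$ small. The weak-$*$ limits of the pairs
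$(e^h,e^{-h})$ include all measurable functions with values in the convex hull of the arc
$\{(e^s,e^{-s}):|s|\le\eta_1\}$. This hull has interior points. By Lemma \ref{lemW},
\eqref{z1} therefore holds on a nonempty open subset of $L^\infty\times L^\infty$. By
analyticity, it holds on the whole convex set where its left side is defined.

\medskip By Zorn's lemma, this space lies in a maximal null space $\Ls$. The space $\Ls$
is closed, since the closure of a null space is null. So
\[
F=\{b\in H:\ [\zeta b]\in\Ls\text{ for all }\zeta\in L^\infty\}
\]
is a closed subspace, and it contains $f$.

\medskip\emph{Step 2: if $b\in F$ and $e=\Pi_\lambda b$, then
$L^4(0,1;\R e)\times\R e\subset\Ls$. In particular $e\in F$.} Fix $\alpha\in\D_1$ and
finitely many times $t_i\in(0,1]$. Let $I=\bigcup_i[t_i-\tau,t_i]$ and
$\alpha^\tau=\alpha1_{I^c}$. For small $\tau$ we have $\alpha^\tau\in\D_1$. Let $\Ls_I$ be
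the space of pairs $(z,0)$ with $z$ supported in $I$.

The endpoint $\V(\alpha^\tau,z)$ does not depend on the restriction of $z$ to $I$. So
$\Xi(\alpha^\tau,\cdot)$ vanishes near $0$ on every line of $\Ls+\Ls_I$ through $0$. By
analyticity and continuity, it vanishes on $\D_2\cap\overline{\Ls+\Ls_I}$. For $a\in H$,
set
\[
j_s(a)=\big(1_{t>s}\,e^{-\nu(t-s)A}a,\ e^{-\nu(1-s)A}a\big)\in\Z\times H .
\]
If $\zeta$ is supported in $[t_i-\tau,t_i]$, then $[\zeta b]$ equals
$j_{t_i}(z_{\zeta b}(t_i))$ modulo $\Ls_I$.

The vectors $z_{\zeta b}(t_i)$ obtained in this way approximate $e$. Indeed, if $\varphi$ is
orthogonal to all of them, then $(\varphi,e^{-\nu sA}b)=0$ for $0<s<\tau$, and hence for all
$s>0$. All the coefficients $(\varphi,\Pi_\lambda b)$ of this Dirichlet series must then
vanish.

Thus $\Xi(\alpha^\tau,\cdot)$ vanishes on $\D_2\cap(\Ls+\mathrm{span}_i\,j_{t_i}(e))$. We
let $\tau\to0$, using Lemma \ref{lemW}(b). This shows that
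$\Ls+\mathrm{span}\{j_s(e):0<s\le1\}$ is null, so it equals $\Ls$. The span is dense in
$L^4(0,1;\R e)\times\R e$, which proves the claim.

\medskip\emph{Step 3: if $a\in F$ is a finite sum of eigenfunctions, then $B(a)\in F$.}
Let $(\alpha,z,c)\in L^\infty\times\Ls$ be close to $(\alpha_*,0,0)$. By Step 2,
$\Theta_1(c+\V(\alpha,z+\zeta a))=0$ for all small $\zeta\in L^\infty$. The convex hull of
an arc of the curve $(s,s^2)$ has interior points. As in Step 1, Lemma \ref{lemW}(c) and
analyticity give $\Theta_1(c+\V_\kappa(\alpha,z))=0$ for all small
$\kappa\in L^\infty\times L^\infty$. For $\kappa_1=0$ and $\kappa_2=-\zeta/\alpha$, this
reads
\[
\Xi\big(\alpha,(z,c)+[\zeta B(a)]\big)=0 .
\]
By analytic continuation in $(\alpha,z,c,\zeta)$, the space
$\Ls+\{[\zeta B(a)]:\zeta\in L^\infty\}$ is null. By maximality, $B(a)\in F$.

\medskip The three steps show that $H_f\subset F$. Step 2 then gives
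$\{0\}\times H_f\subset\Ls$. So $\Theta_1(v_0(1)+c)=\Xi(\alpha_*,0,c)=0$ for all small
$c\in H_f$. This proves {\bf A3}.

\subsection{Conclusion and remarks}
Theorem \ref{ThCrt} gives (i) and (ii) at integer times. Each $\mu P_s$ is stationary for
$P_1$, so it equals $\mu$. Since $\E|u(s)|^2\le C(1+|u_0|^2)$ for $s\le1$, both statements
extend to all times.

It remains to prove (iii). Let $\tilde B$ be the symmetric bilinear form associated with
$B$, and fix an eigenvalue $\lambda$. The vectors
\begin{equation}\label{gen}
\Pi_\lambda\tilde B(\Pi_{\lambda'}f,\Pi_{\lambda''}f),
\end{equation}
where $\lambda'$ and $\lambda''$ range over the spectrum, belong to $H_f$. We claim that they
span $\Pi_\lambda H$ for some $f$.

Among finite sums of eigenfunctions, choose $f$ so that their span has maximal dimension.
Let $\Lambda$ bound the eigenvalues that occur in $f$, and let $\varphi\in\Pi_\lambda H$ be
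orthogonal to the span. We may add to $f$ one eigenfunction, or two with distinct
eigenvalues, all above $\Lambda$. By maximality this does not enlarge the span. Hence the
quadratic form
\[
a\mapsto(B(a),\varphi)=-\int_Da\cdot(a\cdot\nabla)\varphi,
\]
which is bounded on $H$, vanishes on the sum of the eigenspaces above $\Lambda$. This subspace
has finite codimension, so the form tends to $0$ along weakly null sequences. Take
$a_k=k^{-1}\nabla^\perp(\psi\sin(k\xi\cdot x))$, with $\psi\in C_c^\infty(D)$ and
$\xi\in\R^2$. We obtain
\[
\int_D\psi^2\,\xi^\perp\cdot(\xi^\perp\cdot\nabla)\varphi=0.
\]
So the symmetric gradient of $\varphi$ vanishes, and $\varphi=0$ by Korn's inequality. This
proves the claim.

Consequently some determinant $p_\lambda(f)$ of vectors \eqref{gen} is a nonzero polynomial in
finitely many Fourier coefficients. If $p_\lambda(f)\ne0$ for all $\lambda$, then $H_f=H$.

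The restriction of $p_\lambda$ to $H(O)$ is also nonzero, because $H(O)$ projects onto every
finite sum of eigenspaces. Indeed, if a finite sum $\varphi$ of eigenfunctions is orthogonal
to $H(O)$, then $\mathrm{curl}\,\varphi=0$ in $O$. This curl is real analytic in $D$, so
$\|\varphi\|=|\mathrm{curl}\,\varphi|=0$. Theorem \ref{ThNS} is proved. \qed

\begin{Remark}
By {\bf A3} applied at $u=0$, every closed linear subspace that is invariant under \eqref{NS}
contains $H_f$. So $H_f=H$ exactly when the equation has no proper invariant closed subspace.
When $H_f\ne H$, we make no claim about stationary measures outside $H_f$.
\end{Remark}

\begin{Remark}
The proof uses no regularity of $f$, and no boundary condition for the vectors $B(a)$. These
vectors need not belong to the domain of $A$, which is an obstacle to computing iterated
brackets. We do not know whether the Malliavin derivative of \eqref{NS} has dense range in
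$H_f$ for every $f$.
\end{Remark}

\section{The Complex Ginzburg--Landau equation with a linear noise}

\subsection{Notations and main result}
For CGL, the nonlinear damping gives an exponential rate even for a linear noise, and the
condition on $f$ is explicit. Let $H=L^2(0,\pi;\C)$, viewed as a real Hilbert space, and let
$H^1=H^1_0(0,\pi;\C)$. We keep the notations $|\cdot|$, $\|\cdot\|$ and $\X$. Let
$A=-\partial_x^2$ with Dirichlet conditions. For $\nu,c_1>0$ and $c_2,\rho\in\R$, set
\[
L=(\nu+\ii)A-\rho,\qquad N(u)=(c_1+\ii c_2)u^2\bar u .
\]
We consider, with a real Brownian motion $W$,
\begin{equation}\label{CGL}
du+Lu\,dt+N(u)\,dt=f\,dt+\sigma u\,dW,\qquad f=\sum_{k\ge1}f_k\sin kx\in H.
\end{equation}

\begin{Theorem}\label{ThCGL}
Assume that $\sigma\ne0$, and that the set $\{k:f_k\ne0\}$ has greatest common divisor $1$ and
contains an even number. Then \eqref{CGL} has a unique stationary measure $\mu$ on $H$. There
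are $C,\kappa>0$ such that, for every law $\lambda$ on $H$,
\[
\|\lambda P_t-\mu\|_*\le Ce^{-\kappa t}\Big(1+\int|u|^2\lambda(du)\Big).
\]
\end{Theorem}

For instance, $f=\sin x+\sin2x$ is admissible. If the condition on $f$ fails, then the
equation has a symmetry: it leaves invariant the span of the odd modes, or the span of the
modes divisible by some $m>1$.

We set $y=\sigma w-\sigma^2t/2$ and $S(u_0,w)=e^{y(1)}v(1)$, where
\begin{equation}\label{v2}
v'+Lv+e^{2y}N(v)=e^{-y}f,\qquad v(0)=u_0.
\end{equation}

\subsection{Energy estimates and Lyapunov structure}
Let $\Z=L^6((0,1)\times(0,\pi))$. Then $\X\subset\Z$, and $N$ is a bounded cubic map from $\Z$
to $L^2(0,1;H)$. The energy estimate for \eqref{v2} gives
$\|v\|_\X^2\le Ce^{C\|w\|}(1+|u_0|^2)$. The linearized equation with source $h$ satisfies
\[
(|\xi|^2)'+\nu\|\xi\|^2\le C(1+e^{2y}\|v\|^2)|\xi|^2+2(h,\xi).
\]
As in Lemma \ref{lemA}, we obtain the first part of {\bf A0} with
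$K=Ce^{C\|w\|}(1+|u_0|^2)$. The bound on $N(v)$ in $L^2(0,1;H)$ gives a bound on $v(1)$ in
$H^1$, and hence compactness. The control $w=-\tau t/\sigma$ gives
$|u|'\le|f|+(\rho-\tau)|u|$, which proves {\bf A2}.

With $e(t)=e^{t-1}$, It\^o's formula and the inequality $|u|^4\le\pi\|u\|_{L^4}^4$ give
\[
d(e|u|^2)\le e\,\big(C-2\nu\|u\|^2-c_1\|u\|_{L^4}^4\big)dt+dM,\qquad
d\langle M\rangle\le Ce\|u\|_{L^4}^4dt.
\]
So \eqref{en} holds with $b=1$. For complex numbers $u$ and $r$, Young's inequality gives
\[
\mathrm{Re}\big((N(u+r)-N(u))\bar r\big)\ge-C|u|^2|r|^2,
\]
so \eqref{diff} holds as well. Assumptions {\bf A4} and {\bf A1} follow.

\subsection{Conclusion}
We verify {\bf A3} by the argument of Section \ref{SecA3}, with $L$, $N$ and
$\alpha_*=e^{2y_0}$ in place of $\nu A$, $B$ and $e^{y_0}$. Here are the changes.

Since $\alpha$ may be negative, we solve \eqref{aux} by perturbation. For $\alpha\in\D_1$ and
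$\|z\|_\Z<\eta$, the function $v_0$ solves it up to a defect that tends to $0$ in
$L^2(0,1;H)$ with $\eta$. The inequality
\[
\int_0^\pi|\psi(x)|^2|\xi(x)|^2dx\le C\|\psi\|_{L^6}^2\,|\xi|\,\|\xi\|
\]
shows that the linearized operators are uniformly invertible. It also gives uniqueness and
stability in $\X$. So for small $\eta$ the map $\V$ is defined and analytic. Lemma \ref{lemW}
holds on this domain, with the same proof. In part (c), $\zeta_k$ is small,
$\zeta_k^i\rightharpoonup\kappa_i$ for $i=1,2,3$, and the limit nonlinearity is
$N+\sum_i\kappa_iD^iN\,a^i/i!$.

In Step 1 we use the arc $(e^{2s},e^{-s})$, whose convex hull has interior points.

In Step 2, $e$ may be any complex multiple of $b_k\sin kx$, where $b_k$ is a Fourier
coefficient of $b$. Indeed, if
\[
\mathrm{Re}\sum_k\bar\varphi_kb_ke^{-(\nu+\ii)k^2s}=0\qquad\text{for all }s>0,
\]
then all the products $\bar\varphi_kb_k$ vanish, as one sees from the first nonzero term when
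$s\to\infty$.

In Step 3 we use the curve $(s,s^2,s^3)$ and take $\kappa_1=\kappa_2=0$. This shows that
$N(a)\in F$ for every trigonometric polynomial $a\in F$.

By Step 2, $F$ is the closed complex span of $\{\sin kx:k\in\mathcal I\}$, for some set
$\mathcal I$ containing $\{k:f_k\ne0\}$. Let $k,l\in\mathcal I$. By Step 3 and polarization,
$F$ contains
\[
4\sin^2(kx)\sin lx=2\sin lx-\sin(l+2k)x-\sin(l-2k)x .
\]
So $l+2k\in\mathcal I$, and $l-2k\in\mathcal I$ if $l>2k$. By B\'ezout's identity, doing the
additions first, $\mathcal I$ contains every positive integer with the same parity as one of its
elements. Both parities occur, so $F=H$. This proves {\bf A3}. Theorem \ref{ThCGL} now follows
from Theorem \ref{ThCrt}, and we pass to continuous time as for NS. \qed

\end{document}
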